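# $L^2$-torsion and Novikov–Shubin invariants of arbitrary lattices in semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice, uniform or not, in a semisimple Lie group of deficiency $\delta$. For $\delta>0$ we prove that the cellular $L^2$-torsion of $\Gamma$ equals its covolume times the analytic $L^2$-torsion of the symmetric space. It is therefore nonzero exactly when $\delta=1$. We also prove that all Novikov–Shubin invariants of $\Gamma$ are at least $1$, and that they are at most $\delta$ in the $\delta$ middle degrees. There is no restriction on the real or rational rank.

## 1. Introduction

Let $G$ be a noncompact connected semisimple linear Lie group with maximal compact subgroup $K$. Give $X=G/K$ an invariant metric $g$, and put
$$n=\dim X,\qquad \delta=\operatorname{rank}_{\mathbb C}G-\operatorname{rank}_{\mathbb C}K,\qquad I=\Big\{p\in\mathbb Z:\ \tfrac{n-\delta}{2}<p\le\tfrac{n+\delta}{2}\Big\}.$$
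The numbers $n$ and $\delta$ have the same parity.

Let $\Gamma\subset G$ be a lattice. We use the conventions of [K] and [L]. Thus $\alpha_p(\Gamma)$ is the Novikov–Shubin invariant of the $p$-th cellular differential of $E\Gamma$, and $\widetilde\alpha_p=\frac12\min(\alpha_p,\alpha_{p+1})$. If $\delta>0$, then $\Gamma$ is $L^2$-acyclic [CG]. Since $\Gamma$ is residually finite, its cellular $L^2$-torsion $\rho^{(2)}(\Gamma)$ is then defined. If $\Gamma$ has torsion, we define $\rho^{(2)}(\Gamma)$ and $\operatorname{vol}(\Gamma\backslash X)$ by passing to a torsion-free subgroup of finite index and dividing by the index.

### Previously known results

**Uniform lattices.** Olbrich [O], building on work of Borel, Lott, Mathai and Hess–Schick, computed the analytic invariants of $X$. Its $L^2$-torsion per unit volume, $T^{(2)}(X)$, vanishes unless $\delta=1$, and then $(-1)^{(n-1)/2}T^{(2)}(X)>0$. For uniform $\Gamma$ one has $\rho^{(2)}(\Gamma)=\operatorname{vol}(\Gamma\backslash X)\,T^{(2)}(X)$ by [BFKM], and $\alpha_p(\Gamma)=\delta$ for $p\in I$. The comparison theorems between analytic and cellular invariants used here require a compact quotient.

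**Torsion of nonuniform lattices.** Lück and Schick [LS] proved the torsion formula for odd-dimensional real hyperbolic space. Waßermann [W] extended their result to twisted coefficients. Kammeyer [K, Theorem 1.2] proved $\rho^{(2)}(\Gamma)=0$ when $\delta$ is positive and even. The general equality of analytic and cellular torsion is recorded as open in [KKRS], and I know of no later solution. The higher-rank work of Matz–Müller [MM] and Berland [B] concerns regularized analytic torsion in towers of covers, rather than the cellular invariant.

**Novikov–Shubin invariants of nonuniform lattices.** Lott and Lück [LL] proved $0<\alpha_2\le2$ for cusped hyperbolic 3-manifolds. For arithmetic lattices of rational rank one with $\delta>0$, Kammeyer [K, Theorem 1.1] gives
$$\widetilde\alpha_q(\Gamma)\le\delta(M_P)+d(N_P),\qquad q=\lfloor n/2\rfloor. \tag{1.1}$$
Here $P=N_PA_PM_P$ is a proper rational parabolic subgroup, and $d(N_P)\ge1$ is the growth degree of $N_P$.

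### New results

**Theorem A.** *If $\delta>0$, every lattice $\Gamma\subset G$ satisfies*
$$\rho^{(2)}(\Gamma)=\operatorname{vol}(\Gamma\backslash X)\,T^{(2)}(X).$$
*In particular, $\rho^{(2)}(\Gamma)=0$ if $\delta\ge2$, and $(-1)^{(n-1)/2}\rho^{(2)}(\Gamma)>0$ if $\delta=1$.*

The new cases are nonuniform higher-rank lattices of odd deficiency. For example, $\rho^{(2)}(\mathrm{SL}_k(\mathbb Z))$ is positive for $k=3,4$ and zero for all $k\ge5$. The result of [K] covers $k\equiv1,2\pmod4$.

**Theorem B.** *Every lattice $\Gamma\subset G$ satisfies*

1. *$\alpha_p(\Gamma)\ge1$ for all $p\ge1$;*
2. *$\alpha_p(\Gamma)\le\delta$ for all $p\in I$.*

*In particular, if $\delta=1$, then $\alpha_{(n+1)/2}(\Gamma)=1$.*

For $\delta>0$ we obtain $\frac12\le\widetilde\alpha_q(\Gamma)\le\frac\delta2$ in every rational rank. In rational rank one, this upper bound is at most half of (1.1). Indeed, $\delta$ is the least dimension of the split part of a Cartan subalgebra, so $\delta\le\delta(M_P)+1$.

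For the lattices in $\mathrm{SL}_4(\mathbb R)$ for which [K] obtains $\widetilde\alpha_4\le4$, the exact value is $\frac12$. Likewise $\alpha_3(\mathrm{SL}_3(\mathbb Z))=1$, and $\alpha_2=1$ for every cusped hyperbolic 3-manifold. We do not determine the exact values when $\delta\ne1$ or $p\notin I$.

If $\delta=0$, the middle $L^2$-Betti number is positive [CG]. Together with Theorem B(2), this answers Lück's zero-in-the-spectrum question [K, Question 1.4] affirmatively for all torsion-free lattices in $G$.

Finally, we obtain the Lück–Sauer–Wegner conjecture [LSW] on the measure equivalence classes of lattices in all higher-rank simple Lie groups. In [K] this was shown for even deficiency, where both sides vanish.

**Corollary C.** *Let $\Lambda_1,\Lambda_2$ be det-$L^2$-acyclic groups with finite classifying spaces. Suppose they are measure equivalent to a lattice in a connected simple linear Lie group of real rank at least two. Then every measure equivalence coupling $(\Omega,m)$ of $\Lambda_1$ with $\Lambda_2$ satisfies*
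$$\frac{\rho^{(2)}(\Lambda_1)}{m(\Lambda_1\backslash\Omega)}=\frac{\rho^{(2)}(\Lambda_2)}{m(\Omega/\Lambda_2)}.$$

### Method

As in [LS], we exhaust $\Gamma\backslash X$ by compact manifolds $M_R$ and seek a bound on the small spectrum of their covers that is uniform in $R$. We obtain it without analysing the spectrum of the cusps. The part that is cut off has exponentially small volume, which controls the spectrum down to an exponentially small scale. Below that scale we compare $M_R$ with one fixed truncation, at an exponential cost. For Theorem B, the homogeneity of $X$ lets us replace some of these exponential costs by polynomial ones, after discarding a subspace of small von Neumann dimension.

**Conventions.** Both theorems are unaffected by passing to a subgroup of finite index. We may thus assume that $\Gamma$ is torsion-free and that $G$ has trivial centre and no compact factors. By [O] and [BFKM] we may also assume that $M=\Gamma\backslash X$ is noncompact. It is orientable because $G$ is connected. The letters $C,c$ denote positive constants that may change from line to line and never depend on $R$ or $\lambda$. We always have $R\ge6$, so constants can be absorbed into factors $R^C$.

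## 2. The geometry of the end

### 2.1 Horospherical charts

We use the following standard description. After passing to a subgroup of finite index, $M$ is the interior of a compact manifold with corners $\overline M$ whose boundary hypersurfaces are embedded. Moreover, $\overline M$ is covered by the images of maps $\pi$ of the following kind.

* There is a decomposition $X=N\times A\times S$. The subgroup $N\rtimes A\subset G$ acts by left translation on $N\times A$ and trivially on the manifold $S$. The group $N$ is nilpotent, and $\Gamma_N=\Gamma\cap N$ is cocompact in $N$.
* There is an isomorphism $x=(x_1,\dots,x_l):A\to(0,\infty)^l$ and a basis $(Y_j)$ of the Lie algebra of $N$ with $\operatorname{Ad}(a^{-1})Y_j=x(a)^{e_j}Y_j$. Here $e_j\in\mathbb Z_{\ge0}^l$, and all entries of $(m_1,\dots,m_l)=\sum_je_j$ are positive.
* The covering $\Gamma_N\backslash X\to M$ extends to a local diffeomorphism of manifolds with corners
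$$\pi:\ (\Gamma_N\backslash N)\times[0,\infty)^l\times S\longrightarrow\overline M.$$

The case $l=0$, $N=1$, $S=X$ is allowed.

For arithmetic lattices, $\overline M$ is the Borel–Serre compactification, and the $x_i$ are the inverses of the simple roots ([BS]; see also [K, §2]). For lattices in rank-one groups, the description is the cusp decomposition [GR]. It passes to products. By Margulis' arithmeticity theorem [M], every lattice is virtually a product of lattices of these two kinds.

Fix a *b-metric* $b$ on $M$, in the sense of Melrose. This means that in corner coordinates $(x_1,\dots,x_l,y)$, the matrix of $b$ in the coframe $dx_i/x_i,\ dy_j$ is smooth and positive definite up to the boundary. Such a metric exists by a partition of unity. We write $dv_g$ and $dv_b$ for the volume densities.

**Proposition 2.1.** *There are a smooth proper function $u:M\to[1,\infty)$ and a number $R_0\ge6$ with the following properties, where $M_R=\{u\le R\}$.*

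*(a) We have $g\le Cb$ and $ce^{-u}dv_b\le dv_g\le Ce^{-u}dv_b$.*

*(b) For each $k\ge1$, the $g$-covariant derivative $\nabla^ku$ is bounded. On $\{u\ge R_0-4\}$ we have $|du|_g\ge c$.*

*(c) $M_{R_0}$ is a deformation retract of $M$. For $R\ge R_0$ there is a diffeomorphism $h_R:M_{R_0}\to M_R$, homotopic to the inclusion, that is $R^C$-bi-Lipschitz for $b$.*

*Proof.* **Step 1: the metric in a chart.** Let $s_k$ be local coordinates on $S$, and regard the $Y_j$ as left-invariant fields on $N$. The frame
$$x^{-e_j}Y_j,\qquad x_i\partial_{x_i},\qquad \partial_{s_k}$$
is $NA$-invariant. Hence the coefficients of $g$ and of its connection in this frame depend only on $s$. Put $u_\pi=-\sum m_i\log x_i$ and $v=\log(dv_b/dv_g)$. We draw three conclusions.

* The monomials $x^{e_j}$ are bounded on compact subsets of the chart. So $g\le Cb$ there, and hence on $M$.
* The function $u_\pi-v\circ\pi$ is smooth up to the boundary.
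* Let $\psi(x,s)$ be smooth and compactly supported in $[0,\infty)^l\times S$. Then each $g$-covariant derivative of $\psi$ is bounded. On its support, so is each derivative of $u_\pi$ of positive order.

**Step 2: the function $u$.** For a compactly supported function $f$ on a chart, let $\pi_*f$ be its sum over the fibres of $\pi$. The number of nonzero terms is uniformly bounded. By compactness, choose finitely many charts $\pi_j$ and functions $\psi_j(x,s)\ge0$ as in Step 1 such that $\Psi=\sum_j\pi_{j*}\psi_j$ is positive on $\overline M$. Set
$$u=\Psi^{-1}\sum_j\pi_{j*}(\psi_ju_{\pi_j}).$$
Then $u-v$ is smooth on $\overline M$, which proves (a).

To bound the derivatives of $u$ at a point $z\in M$, write
$$u-v(z)=\Psi^{-1}\sum_j\pi_{j*}\big(\psi_j\cdot(u_{\pi_j}-v(z))\big).$$
At $z$ and its relevant preimages, each factor and each of its derivatives is bounded independently of $z$. The Leibniz rule gives the first assertion of (b).

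In any corner coordinates, with $t_i=-\log x_i$, we have
$$u=\sum_i m_it_i+(\text{a smooth function of }x,y),\qquad m_i>0. \tag{2.1}$$
So $u$ is proper and bounded below. Add a constant to make $u\ge1$.

**Step 3: a flow with polynomial distortion.** For each boundary hypersurface $H$, choose a defining function $x_H$. By a partition of unity, choose a smooth vector field $V_H$ on $\overline M$ that satisfies $V_Hx_H=1$ on $H$ and is tangent to all other boundary hypersurfaces. Put
$$E=\sum_H(x_H\log x_H)V_H.$$
Near a boundary point, use the functions $x_H$ vanishing there as the coordinates $x_i$. Then
$$E=\sum_it_i\partial_{t_i}+\sum_it_ie^{-t_i}W_i+W_0,$$
where $W_0,\dots,W_l$ are combinations of the $\partial_{t_k}$ and $\partial_{y_j}$ with coefficients smooth in $(x,y)$.

It follows that the coefficients of $E$ have bounded first derivatives in $(t,y)$. Also, if $f$ is smooth in $(x,y)$, then $Ef$ and its first derivatives in $(t,y)$ are bounded. Apply this to (2.1) and to the coefficients of $b$. Using finitely many coordinate patches, we get
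$$Eu=u+O(1),\qquad |d(Eu)|_b\le C,\qquad |E|_b\le Cu,\qquad |\mathcal L_Eb|_b\le C.$$

Choose $R_0\ge6$ so that $Eu\ge u/2$ on $\{u\ge R_0-4\}$. There $|du|_g\ge c|du|_b\ge c$, which completes (b). On the same set, put $Z=E/(Eu)$. Then $Zu=1$, and
$$|\mathcal L_Zb|_b\le\frac{|\mathcal L_Eb|_b}{Eu}+\frac{2\,|d(Eu)|_b\,|E|_b}{(Eu)^2}\le\frac Cu.$$
The flow $\Phi_s$ of $Z$ identifies $\{u\ge R_0\}$ with $\partial M_{R_0}\times[0,\infty)$, so $M_{R_0}$ is a deformation retract. Integrating the last inequality along a flow line that stays in $M_R$ shows that $d\Phi_s$ and its inverse have $b$-norm at most $R^C$ along it.

Fix a smooth nondecreasing function $\kappa$ that is $0$ on $(-\infty,R_0-3]$ and $1$ on $[R_0-2,\infty)$. Put $s(r)=(R-R_0)\kappa(r)$, and define $h_R(z)=\Phi_{s(u(z))}(z)$, with $h_R(z)=z$ where $\kappa(u(z))=0$. This is a diffeomorphism $M_{R_0}\to M_R$, and
$$dh_R=d\Phi_s\circ(1+s'\,Z\otimes du).$$
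The second factor has norm at most $CR$. Its inverse is $1-\frac{s'}{1+s'}Z\otimes du$, which is bounded. This proves (c). ∎

By (c) we have $\operatorname{vol}_b(M_R)\le R^C$. Together with (a), this gives
$$\int_{M_R}e^u\,dv_g\le R^C,\qquad \operatorname{vol}_g\{u\ge R-3\}\le R^Ce^{-R}. \tag{2.2}$$

Diagonalize $g$ with respect to $b$ at a point, with eigenvalues $r_i^2$. By (a), $r_i\le C$ and $\prod r_i\ge ce^{-u}$. So every partial product of the $r_i$ lies between $ce^{-u}$ and $C$. Hence every form $\beta$ satisfies
$$c|\beta|_b\le|\beta|_g\le Ce^u|\beta|_b. \tag{2.3}$$

Lift everything to $X$, and let $X_R$ be the preimage of $M_R$. It is a cocompact model for $E\Gamma$. Write $\|\cdot\|$ and $\|\cdot\|_b$ for the $L^2$-norms defined by $g$ and $b$, and put $w=e^{u/2}$. By (a) and (2.3), forms on $X_R$ satisfy
$$\|w^{-1}\beta\|\le C\|\beta\|_b,\qquad \|\beta\|_b\le C\|w\beta\|. \tag{2.4}$$
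We write $w_R$ for the function on $X$ that equals $w$ on $X_R$ and $0$ elsewhere. Thus $w_R\le e^{R/2}$.

### 2.2 Doubles

The flow of $\nabla u/|\nabla u|^2$ defines a projection $\varpi:\{R-1\le u\le R\}\to\partial X_R$. Using a fixed cutoff function of $u-R$, interpolate between $g$ and $du^2+\varpi^*g$. This gives an invariant metric $g_R$ on $X_R$ that equals $g$ on $\{u\le R-1\}$ and is a product on $\{u\ge R-\frac12\}$. Let $Y_R$ be the double of $(X_R,g_R)$. It is a free cocompact $\Gamma$-manifold without boundary. Extend $u$ to $Y_R$ by reflection.

The space $X$ has bounded geometry. By Proposition 2.1(b), the flow above has uniformly bounded derivatives of every order for times of length at most one. The implicit function theorem also gives charts of uniform size in $X$ in which $u$ is a coordinate. Hence $cg\le g_R\le Cg$, and **the manifolds $Y_R$ have bounded geometry uniformly in $R$**. That is, their injectivity radii are bounded below, and each covariant derivative of the curvature is bounded. We need no such bound on the injectivity radius of $\Gamma\backslash Y_R$.

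We use two standard consequences ([CGT], [R, §2]).

**(H1)** On $X$ and the $Y_R$, the elliptic estimates for powers of the Hodge Laplacian $\Delta$ hold with uniform constants. The on-diagonal heat kernel expansion for $0<t\le1$ holds uniformly, with bounded and locally determined coefficients.

**(H2)** Fix $t>0$. If the ball of radius $r$ around $y\in Y_R$ is isometric to a ball in $X$, then in each degree the local heat trace at $y$ differs from that of $X$ by $o(1)$ as $r\to\infty$, uniformly in $R$. This follows from finite propagation speed.

Let $\chi$ be the indicator function of $\{u\ge R-2\}$. Let $\phi$ be a fixed smooth function of $u-R$, with values in $[0,1]$, that is $1$ for $u\le R-2$ and $0$ for $u\ge R-\frac32$. Then
$$1-\phi\le\chi,\qquad |d\phi|_g\le C\chi.$$

## 3. Spectral tools

A *submodule* is a closed $\Gamma$-invariant subspace of a Hilbert $\Gamma$-module. Dimensions and codimensions are von Neumann dimensions, and all operators are $\Gamma$-equivariant. Put $\|T\|_2^2=\operatorname{tr}_\Gamma T^*T=\operatorname{tr}_\Gamma TT^*$. We use three elementary facts.

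**(D1)** Codimension is subadditive under intersections. It does not increase under preimages by bounded operators.

**(D2)** If $\|T\xi\|\ge\eta\|\xi\|$ on a submodule $V$, then $\dim V\le\eta^{-2}\|T\|_2^2$. By the spectral theorem, it follows that $\|T\xi\|\le\eta\|\xi\|$ on a submodule of codimension at most $\eta^{-2}\|T\|_2^2$.

**(D3)** Let $D$ be closed and densely defined. Let $T$ be a bounded injection of a module $V$ into $\operatorname{dom}D$ with $\|DT\xi\|\le\lambda\|T\xi\|$. Then $\dim V\le\operatorname{tr}_\Gamma 1_{[0,\lambda]}(|D|)$, because $1_{[0,\lambda]}(|D|)T$ is injective. If $TV\perp\ker D$, we may replace $[0,\lambda]$ by $(0,\lambda]$.

For a Riemannian $\Gamma$-manifold $W$, let $d$ have its maximal domain in the $L^2$-forms, and let $\Delta=d^*d+dd^*$. If $W$ has boundary, this means absolute boundary conditions. Define
$$F_p(W;\lambda)=\operatorname{tr}_\Gamma 1_{(0,\lambda]}(|d|)\ \text{ on $(p-1)$-forms},\qquad \nu(W;\lambda)=\operatorname{tr}_\Gamma1_{[0,\lambda^2]}(\Delta)\ \text{ on all forms}.$$
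By the Hodge decomposition, $\nu=\sum_pb_p^{(2)}+2\sum_pF_p$.

Suppose an equivariant diffeomorphism $W\to W'$ distorts $L^2$-norms by at most a factor $L$ in either direction. It then distorts distances to $\ker d$ by at most $L$. Applying (D3) to the projection onto $(\ker d)^\perp$ gives
$$F_p(W;\lambda)\le F_p(W';L^2\lambda),\qquad \nu(W;\lambda)\le\nu(W';L^2\lambda). \tag{3.1}$$

Put $F_p(\lambda)=F_p(X_{R_0},b;\lambda)$. Analytic and cellular $L^2$-Betti numbers and Novikov–Shubin invariants agree for compact manifolds with boundary [LL, §5]. Hence
$$\alpha_p(\Gamma)=\liminf_{\lambda\to0}\frac{\log F_p(\lambda)}{\log\lambda},$$
with value $\infty^+$ if $F_p$ vanishes near $0$. By Proposition 2.1(c) and (3.1),
$$F_p(R^{-C}\lambda)\le F_p(X_R,b;\lambda)\le F_p(R^C\lambda). \tag{3.2}$$

Put $f_p(\lambda)=F_p(X,g;\lambda)$. By homogeneity this is $\operatorname{vol}(M)$ times a finite function depending only on $X$. Olbrich's Plancherel computation [O, §4] shows that $f_p$ vanishes near $0$ if $p\notin I$, and that
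$$c\lambda^\delta\le f_p(\lambda)\le C\lambda^\delta\qquad(p\in I,\ 0<\lambda\le1). \tag{3.3}$$
So $f_p(\lambda)\le C\lambda$ on bounded intervals, for every $p$. If $\delta>0$, then $X$ has no nonzero $L^2$-harmonic forms, and the same bound holds for $\nu(X;\lambda)$.

Let $T$ be a bounded **$G$-equivariant** operator on forms on $X$ whose range lies in that of $1_{[0,1]}(\Delta)$. Then $TT^*$ has a smooth kernel whose trace on the diagonal is constant. Therefore (2.2) gives
$$\|w_RT\|_2^2=\frac{\|T\|_2^2}{\operatorname{vol}(M)}\int_{M_R}e^u\,dv_g\le R^C\|T\|_2^2. \tag{3.4}$$

The next lemma says that almost all forms of low energy are extremely small where we cut.

**Lemma 3.1.** *Let $W$ be $X$, $Y_R$ or $(X_R,g_R)$. Let $P=1_{[0,1]}(\Delta)$ and $\mathcal H=\operatorname{im}P$. There is a submodule $\mathcal H'\subset\mathcal H$ on which, in the norm of $W$,*
$$\|\chi\omega\|\le e^{-2R}\|\omega\|,$$
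*and whose codimension in $\mathcal H$ is at most $C_\varepsilon e^{-(1-\varepsilon)R}$ for every $\varepsilon>0$.*

*Proof.* First let $W$ be $X$ or $Y_R$, and put $\eta=e^{-2R}$. The spectral theorem for $P\chi P$ gives $\mathcal H=\mathcal H'\oplus V$, where $\|\chi\omega\|\le\eta\|\omega\|$ on $\mathcal H'$ and $\|\chi\omega\|\ge\eta\|\omega\|$ on $V$.

Let $\psi$ be a fixed smooth function of $u-R$ that is $0$ for $u\le R-3$ and $1$ for $u\ge R-2$. Multiplication by $\psi$ is bounded below by $\eta$ on $V$. So $\psi V$ is a submodule of the same dimension. The derivatives of $\psi$ are uniformly bounded. By (H1), for $k\ge1$ and $\omega\in V$,
$$\|\Delta^k(\psi\omega)\|\le C_k\|\omega\|\le C_k\eta^{-1}\|\psi\omega\|,$$
where we take $C_k\ge1$.

Put $\Lambda=(2C_k/\eta)^{1/k}$ and $\Pi=1_{[0,\Lambda]}(\Delta)$. Then $\|(1-\Pi)\beta\|\le\frac12\|\beta\|$ for $\beta\in\psi V$. If $\chi'$ is the indicator of $\{u\ge R-3\}$, it follows that $\|\Pi\chi'\beta\|\ge\frac12\|\beta\|$ on $\psi V$.

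Since $\Pi\le e\cdot e^{-\Delta/\Lambda}$, (H1) gives $\operatorname{tr}\Pi(y,y)\le C\Lambda^{n/2}$. By (D2) and (2.2),
$$\dim V\le4\|\Pi\chi'\|_2^2\le \Lambda^{n/2}R^Ce^{-R}\le C_k'R^Ce^{-(1-n/k)R}.$$
Choose $k>n/\varepsilon$.

The absolute Laplacian of $(X_R,g_R)$ is the restriction of the Laplacian of $Y_R$ to reflection-invariant forms. Since $P\chi P$ commutes with the reflection, the third case follows. ∎

## 4. Proof of Theorem B

Fix $p$. On $(p-1)$-forms on $X$, write the polar decomposition $d=U|d|$. For an interval $J$, put $Q_J=1_J(|d|)$. These operators are $G$-equivariant. Throughout this section, $\mu=e^{-R}$.

### 4.1 The inequality $\alpha_p(\Gamma)\ge1$

**Proposition 4.1.** *Let $0<\varepsilon<1$. For all sufficiently large $R$,*
$$F_p\big(X_R,b;e^{-(1+\varepsilon)R}\big)\le C_\varepsilon e^{-(1-\varepsilon)R}.$$

*Proof.* Put $\lambda=e^{-(1+\varepsilon)R}$, and let $V$ be the spectral submodule whose dimension we must bound. Each $\omega\in V$ is $b$-orthogonal to $\ker d$ and satisfies $\|d\omega\|_b\le\lambda\|\omega\|_b$. We impose three conditions on $\omega$, each defining a submodule of $V$ of small codimension. We then show that together they force $\omega=0$.

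**First condition.** Let $\omega'$ be the $g_R$-orthogonal projection of $\omega$ onto the $g_R$-orthogonal complement of $\ker d$. Then $d\omega'=d\omega$ and $d^*\omega'=0$. With $P$ as in Lemma 3.1 for $(X_R,g_R)$, we therefore have $\|(1-P)\omega'\|_{g_R}\le\|d\omega\|_{g_R}$.

Require $P\omega'\in\mathcal H'$. This costs codimension at most $C_\varepsilon e^{-(1-\varepsilon)R}$. By (2.4) and $\lambda\ge e^{-2R}$, it implies
$$\|\chi\omega'\|\le C\big(\|d\omega\|+e^{-2R}\|\omega\|\big)\le Ce^{R/2}\lambda\|\omega\|_b. \tag{4.1}$$

Extend $\xi=\phi\omega'$ by zero to $X$, and put
$$\sigma=w^{-1}d\xi=w^{-1}(\phi\,d\omega+d\phi\wedge\omega').$$
Both $\xi$ and $\sigma$ depend boundedly and linearly on $\omega\in V$, and $d\xi=w_R\sigma$. On the support of $d\phi$ we have $w^{-1}\le Ce^{-R/2}$. So (2.4) and (4.1) give
$$\|\sigma\|\le C\lambda\|\omega\|_b. \tag{4.2}$$

**Second condition.** Require $Q_{(0,\mu]}\xi=0$. This costs codimension at most $f_p(\mu)\le Ce^{-R}$.

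For $J$ bounded away from zero, put $B_J=|d|^{-1}Q_JU^*$. Then $B_Jd\xi=Q_J\xi$. So $\xi$ differs from $B_{(\mu,\infty)}w_R\sigma$ by a closed $L^2$-form. On $X_R$ we obtain
$$\omega\equiv(1-\phi)\omega'+\big(B_{(\mu,\infty)}w_R\sigma\big)\big|_{X_R}\pmod{\ker d}. \tag{4.3}$$

**Third condition.** Since $\|B_{(1,\infty)}\|\le1$, we have $\|w_RB_{(1,\infty)}w_R\|\le e^R$. For the remaining part put $T=|d|^{-1/2}Q_{(\mu,1]}$, so that
$$w_RB_{(\mu,1]}w_R=(w_RT)(w_RUT)^*. \tag{4.4}$$
Since $f_p(s)\le Cs$, integration by parts gives
$$\|T\|_2^2=\|UT\|_2^2=\int_{(\mu,1]}\frac{df_p(s)}{s}\le f_p(1)+\int_\mu^1\frac{f_p(s)}{s^2}\,ds\le CR.$$
By (3.4), both factors in (4.4) have $\|\cdot\|_2$-norm at most $R^C$. By (D2), each is bounded by $e^{R/2}$ on a submodule of codimension at most $R^Ce^{-R}$. By (D1), at a cost of $R^Ce^{-R}$ in codimension we can therefore ensure
$$\|w_RB_{(\mu,\infty)}w_R\sigma\|\le2e^R\|\sigma\|. \tag{4.5}$$

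**Conclusion.** Suppose $\omega$ satisfies all three conditions. It has the least $b$-norm in its class modulo $\ker d$. Hence (4.3) and (2.4), followed by (4.5), (4.1) and (4.2), give
$$\|\omega\|_b\le Ce^{R/2}\|\chi\omega'\|+Ce^R\|\sigma\|\le Ce^R\lambda\|\omega\|_b=Ce^{-\varepsilon R}\|\omega\|_b.$$
For large $R$ this forces $\omega=0$. So $\dim V$ is at most the sum of the three codimensions. ∎

By (3.2), we have $F_p(R^{-C}e^{-(1+\varepsilon)R})\le C_\varepsilon e^{-(1-\varepsilon)R}$ for all large real $R$. Since $\varepsilon$ is arbitrary,
$$F_p(\lambda)\le C_a\lambda^a\qquad(0<\lambda\le1)\quad\text{for every }a<1. \tag{4.6}$$
This proves Theorem B(1).

### 4.2 The inequality $\alpha_p(\Gamma)\le\delta$

**Proposition 4.2.** *For all sufficiently large $R$ and all $\lambda\in(e^{-R},1]$,*
$$F_p(R^C\lambda)\ge\tfrac12f_p(\lambda)-Ce^{-R/2}.$$

*Proof.* Put $Q=Q_{(\mu,\lambda]}$ and $m=\operatorname{tr}_\Gamma Q$. Then $m\ge f_p(\lambda)-Ce^{-R}$. By (3.4),
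$$\|w_RQ\|_2^2\le R^Cm,\qquad\|w_R\,dQ\|_2^2\le R^C\lambda^2m.$$
By (D2), after enlarging $C$, there is a submodule of $\operatorname{im}Q$ of codimension at most $m/2$ on which
$$\|w_R\omega\|\le R^C\|\omega\|,\qquad\|w_R\,d\omega\|\le R^C\lambda\|\omega\|. \tag{4.7}$$

For $\omega\in\operatorname{im}Q$ put $\beta=U|d|^{-1}\omega$. Then $d^*\beta=\omega$ and $\|\beta\|\le e^R\|\omega\|$. Both forms lie in the module $\mathcal H$ of Lemma 3.1 for $X$. Require both to lie in $\mathcal H'$. We obtain a submodule $V$ with
$$\dim V\ge m/2-Ce^{-R/2}$$
on which (4.7) holds and also
$$\|\chi\omega\|\le e^{-2R}\|\omega\|,\qquad\|\chi\beta\|\le e^{-R}\|\omega\|. \tag{4.8}$$

For $\omega\in V$ write $\omega|_{X_R}=\zeta+T\omega$, where $\zeta$ is closed and $T\omega$ is $b$-orthogonal to $\ker d$. By (2.4) and (4.7),
$$\|\zeta\|\le Ce^{R/2}\|\zeta\|_b\le Ce^{R/2}\big\|\omega|_{X_R}\big\|_b\le R^Ce^{R/2}\|\omega\|.$$
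Extend $\phi\zeta$ by zero to $X$. By (4.8),
$$|\langle\phi\zeta,\omega\rangle|=|\langle\phi\zeta,d^*\beta\rangle|=|\langle d\phi\wedge\zeta,\beta\rangle|\le R^Ce^{-R/2}\|\omega\|^2.$$
On the other hand, (4.8) gives $\langle\phi\omega,\omega\rangle\ge(1-e^{-4R})\|\omega\|^2$. So for large $R$,
$$\tfrac12\|\omega\|^2\le|\langle\phi T\omega,\omega\rangle|\le\|w^{-1}T\omega\|\,\|w_R\omega\|\le R^C\|T\omega\|_b\,\|\omega\|.$$
Thus $T$ is injective, and
$$\|dT\omega\|_b\le C\|w_R\,d\omega\|\le R^C\lambda\|\omega\|\le R^{C'}\lambda\|T\omega\|_b.$$
By (D3), $\dim V\le F_p(X_R,b;R^{C'}\lambda)$. Now apply (3.2). ∎

Let $p\in I$. For small $\lambda$ take $R=2(\delta+1)|\log\lambda|$, so that $e^{-R/2}=\lambda^{\delta+1}$. Proposition 4.2 and (3.3) give
$$F_p\big(\lambda|\log\lambda|^C\big)\ge c\lambda^\delta.$$
Hence $\alpha_p(\Gamma)\le\delta$. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem A

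Let $\delta>0$. If $n$ is even, both sides of the formula vanish, by [K, Theorem 1.2] and [O]. So assume that $n$ is odd.

**Lemma 5.1.** *There is $a>0$ such that $\nu(Y_R;\lambda)\le C\lambda^a$ for all $R\ge R_0$ and $0<\lambda\le1$.*

*Proof.* We first compare $Y_R$ with $X$. Let $\omega$ lie both in the range of $1_{[0,\lambda^2]}(\Delta)$ on $Y_R$ and in the module $\mathcal H'$ of Lemma 3.1. Regard $\phi\omega$ as a form on two copies of $X$. Then
$$\|\phi\omega\|\ge\tfrac12\|\omega\|,\qquad\|(d+d^*)(\phi\omega)\|\le(\lambda+Ce^{-2R})\|\omega\|.$$
By (D3), Lemma 3.1 and the linear bound on $\nu(X;\cdot)$,
$$\nu(Y_R;\lambda)\le2\nu(X;2\lambda+Ce^{-2R})+Ce^{-R/2}\le C(\lambda+e^{-R/2}). \tag{5.1}$$

Next we compare $Y_R$ with the fixed truncation. The reflection of $Y_R$ reverses orientation, so the Hodge star exchanges invariant and anti-invariant forms. Therefore $\nu(Y_R;\lambda)=2\nu(X_R,g_R;\lambda)$. By (2.4), Proposition 2.1(c) and (3.1), there is a constant $A\ge1$ with
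$$\nu(Y_R;\lambda)\le2\nu(X_{R_0},b;e^{AR}\lambda). \tag{5.2}$$
Since $\Gamma$ is $L^2$-acyclic, (4.6) gives $\nu(X_{R_0},b;s)\le Cs^{1/2}$ for $s\le1$.

If $\lambda\le e^{-2AR}$, then $e^{AR}\lambda\le\lambda^{1/2}$, and (5.2) gives $\nu(Y_R;\lambda)\le C\lambda^{1/4}$. If $\lambda\ge e^{-2AR}$, then (5.1) gives $\nu(Y_R;\lambda)\le C\lambda^{1/(4A)}$. So $a=1/(4A)$ works. ∎

On $Y_R$ define
$$k_R(t,y)=\tfrac12\sum_p(-1)^pp\,\operatorname{tr}e^{-t\Delta_p}(y,y).$$
Since $n$ is odd, the heat expansion has no constant term. By (H1), for $0<t\le1$,
$$k_R(t,y)=\sum_{0\le j<n/2}a_{j,R}(y)\,t^{j-n/2}+r_R(t,y),\qquad|a_{j,R}|\le C,\quad|r_R|\le Ct^{1/2}. \tag{5.3}$$
The zeta-regularized definition of analytic $L^2$-torsion [L, §3.5] thus reads
$$\rho^{(2)}_{\rm an}(Y_R)=\int_{\Gamma\backslash Y_R}\Big(\sum_j\frac{a_{j,R}(y)}{j-n/2}+\int_0^1r_R(t,y)\frac{dt}t\Big)dy+\int_1^\infty\!\!\int_{\Gamma\backslash Y_R}k_R(t,y)\,dy\,\frac{dt}t. \tag{5.4}$$
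The corresponding quantities $k_X$, $a_{j,X}$, $r_X$ on $X$ do not depend on the point. By definition,
$$T^{(2)}(X)=\sum_j\frac{a_{j,X}}{j-n/2}+\int_0^1r_X(t)\frac{dt}t+\int_1^\infty k_X(t)\frac{dt}t. \tag{5.5}$$

**Lemma 5.2.** $\displaystyle\lim_{R\to\infty}\rho^{(2)}_{\rm an}(Y_R)=2\operatorname{vol}(M)\,T^{(2)}(X)$.

*Proof.* By symmetry, each integral over $\Gamma\backslash Y_R$ in (5.4) is twice an integral over $M_R$ against $dv_{g_R}$. We have $dv_{g_R}\le C\,dv_g$, with $dv_{g_R}=dv_g$ on $M_{R-1}$, and $M$ has finite volume.

Fix $y\in X$. Since $du$ is bounded, the distance from $y$ to $\{u\ge R-1\}$ tends to infinity with $R$. Hence $a_{j,R}(y)=a_{j,X}$ for large $R$. By (H2), $k_R(t,y)\to k_X(t)$ for every $t>0$, and so $r_R(t,y)\to r_X(t)$.

By (5.3) and dominated convergence, the first term of (5.4) tends to $2\operatorname{vol}(M)$ times the first two terms of (5.5).

For $t\ge1$ the local heat traces are bounded by their values at $t=1$. So for each such $t$,
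$$\int_{\Gamma\backslash Y_R}k_R(t,y)\,dy\longrightarrow2\operatorname{vol}(M)\,k_X(t).$$
The left side has absolute value at most $n\operatorname{tr}_\Gamma e^{-t\Delta}$. By Lemma 5.1 and (H1),
$$\operatorname{tr}_\Gamma e^{-t\Delta}\le\int_{[0,1]}e^{-t\lambda^2}\,d\nu(Y_R;\lambda)+e^{1-t}\operatorname{tr}_\Gamma e^{-\Delta}\le Ct^{-a/2},$$
uniformly in $R$. This bound is integrable against $dt/t$ on $[1,\infty)$. Dominated convergence therefore applies to the last term of (5.4) as well. ∎

It remains to identify $\rho^{(2)}_{\rm an}(Y_R)$. The theorem of Burghelea, Friedlander, Kappeler and McDonald ([BFKM], [L, Theorem 3.149]) states that analytic and cellular $L^2$-torsion agree for a free proper cocompact Riemannian $\Gamma$-manifold without boundary that is of determinant class. By Lemma 5.1, $Y_R$ is $L^2$-acyclic and of determinant class. Hence $\rho^{(2)}_{\rm an}(Y_R)=\rho^{(2)}(Y_R)$.

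Now $Y_R=X_R\cup_{\partial X_R}X_R$, and $X_R$ is a cocompact model for $E\Gamma$. Both $Y_R$ and $X_R$ are $L^2$-acyclic, so $\partial X_R$ is too, by Mayer–Vietoris. Since $\Gamma$ is residually finite, all three are of determinant class, and their torsion is a homotopy invariant [L, Chapter 13]. The sum formula [L, Theorem 3.93] gives
$$\rho^{(2)}(Y_R)=2\rho^{(2)}(\Gamma)-\rho^{(2)}(\partial X_R).$$
The manifold $\partial M_R$ is closed, orientable and even-dimensional. So $\rho^{(2)}(\partial X_R)=0$ by Poincaré duality [L, Theorem 3.93].

Thus $\rho^{(2)}_{\rm an}(Y_R)=2\rho^{(2)}(\Gamma)$ for every $R\ge R_0$. Lemma 5.2 now proves Theorem A. ∎

## 6. Proof of Corollary C

Let $G$ be the simple group in the statement, and put $H=\operatorname{Aut}(\operatorname{Ad}G)$. This group is unimodular and contains $\operatorname{Ad}G$ with finite index.

Both sides of the asserted identity are unchanged if we replace the $\Lambda_i$ by subgroups of finite index. The $\Lambda_i$ are torsion-free. So by Furman's rigidity theorem [F, Theorem 3.1], we may assume that both are lattices in $\operatorname{Ad}G$. They are $L^2$-acyclic, so $\delta>0$. By [F, Theorem 4.1], there is a measurable map $\Phi:\Omega\to H$ with $\Phi(\gamma_1\omega\gamma_2)=\gamma_1\Phi(\omega)\gamma_2$ for $\gamma_i\in\Lambda_i$ and almost all $\omega$.

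Choose $f\ge0$ on $H$ with integral one. The function $f(h_1\Phi(\omega)h_2)$ on $H\times\Omega\times H$ is invariant under the measure-preserving transformations
$$(h_1,\omega,h_2)\longmapsto(h_1\gamma_1^{-1},\ \gamma_1\omega\gamma_2,\ \gamma_2^{-1}h_2).$$
Two fundamental domains for this action are $H\times(\Lambda_1\backslash\Omega)\times(\Lambda_2\backslash H)$ and $(H/\Lambda_1)\times(\Omega/\Lambda_2)\times H$. Integrating over each gives
$$m(\Lambda_1\backslash\Omega)\operatorname{vol}(\Lambda_2\backslash H)=\operatorname{vol}(H/\Lambda_1)\,m(\Omega/\Lambda_2).$$
By Theorem A, $\rho^{(2)}(\Lambda_i)$ is a constant multiple of the covolume of $\Lambda_i$, with the same constant for $i=1,2$. The corollary follows. ∎
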